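\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\bT}{\mathbb T}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cA}{\mathcal A}
\newcommand{\m}{\mathfrak m}\newcommand{\fc}{\mathfrak c}\newcommand{\fz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}\newcommand{\fd}{\mathfrak d}\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}\newcommand{\fk}{\mathfrak k}\newcommand{\fM}{\mathfrak M}
\newcommand{\bh}{\mathbf h}\newcommand{\be}{\mathbf e}
\newcommand{\Db}{\bar D}\newcommand{\oQ}{\overline{\Q}}\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\pol}{\mathrm{pol}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\val}{val}
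\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\len}{length}
\newcommand{\sm}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{subsection}

\title{Eisenstein $R=\mathbb T$ at every prime via duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hsu, Wake, and Wang-Erickson proved an $R=\bT$ theorem for $\omega\oplus1$ when
$p\ge5$, the level is a suitable product of two primes, and $R/pR$ has dimension
three. We treat all primes $p$, including $2$ and $3$, with no hypothesis on the
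rank. We prove $R=\bT$ as soon as ramification is unrestricted at one prime. At
squarefree level we prove that the kernel of $R\to\bT$ is finite, and we determine
it for all odd $p$. It can be non-zero when $p$ is $2$ or $3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
Let $p$ be a prime and let $\omega$ be the mod-$p$ cyclotomic character. We compare
the pseudodeformation ring $R$ of $\omega\oplus1$ with the Eisenstein Hecke algebra
$\bT$ of weight $2$.

Hsu, Wake, and Wang-Erickson \cite{HWWE} take $p\ge5$ and level $\ell_0\ell_1$. They
assume that $\ell_0\equiv1$ and $\ell_1\not\equiv0,\pm1\pmod p$, that $\ell_1$ is a
$p$th power modulo $\ell_0$, and that exactly one cusp form of level $\ell_0$ is
Eisenstein modulo $p$. They show that $\dim R/pR>3$ if and only if two explicit
invariants vanish, and they prove $R=\bT$ when the dimension is $3$. They conjecture
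that $R=\bT$ at all squarefree levels.

In this paper, a \emph{level} consists of
\begin{itemize}
\item a squarefree integer $N$, which may be divisible by $p$,
\item an Atkin--Lehner sign $\varepsilon_\ell=\pm1$ for each prime $\ell\mid N$, and
\item a finite set $Q$ of primes not dividing $Np$.
\end{itemize}
The ring $R_{N,Q}$ imposes the unramified-or-Steinberg condition at $N$ and no
condition at $Q$. It surjects onto a Hecke algebra $\bT_{N,Q}$ for
$\Gamma_0(N\prod_{q\in Q}q^2)$. The definitions are in \S\ref{sec:def}. We omit $Q$
from the notation when it is empty.

\begin{thm}\label{thm:A}
Let $p$ be any prime. If $Q$ is non-empty, then $R_{N,Q}\to\bT_{N,Q}$ is an
isomorphism.
\end{thm}

\begin{thm}\label{thm:B}
Assume that some $\varepsilon_\ell$ is $-1$, and let $\fz=\ker(R_N\to\bT_N)$.
\begin{enumerate}
\item For every $p$, the ideal $\fz$ is finite. For any two distinct primes
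$q,q'\nmid Np$,
\[
R_N\cong\bT_{N,\{q\}}\otimes_{\bT_{N,\{q,q'\}}}\bT_{N,\{q'\}}.
\]
\item If $p\ge5$, then $\fz=0$.
\item If $p=3$, then $\fz$ has order $3$ in the following two cases, and is zero in
all others:
\begin{enumerate}[label=(\alph*)]
\item exactly one prime $\ell\mid N$ satisfies $\ell\equiv-\varepsilon_\ell\pmod3$,
and this prime is $1$ modulo $3$;
\item no prime factor of $N$ is $2$ modulo $3$, $\prod_{\ell\mid N}\varepsilon_\ell=1$,
and $\varepsilon_3=1$ if $3\mid N$.
\end{enumerate}
\item If $p=2$ and $N\equiv1\pmod4$ is prime, then $\fz\ne0$.
\end{enumerate}
\end{thm}

Thus the conjecture of \cite{HWWE} holds under their standing assumption $p\ge5$, and
that assumption cannot be dropped. In the setting of their main theorem, the two
invariants vanish if and only if there is more than one Eisenstein newform of level
$\ell_0\ell_1$. When $p=2$, part (1) describes $R_N$ exactly in terms of modular forms,
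but we do not obtain a closed formula for the order of $\fz$.

\subsection{Earlier work}
At prime level, Calegari and Emerton \cite{CE} proved an $R=\bT$ theorem for all $p$
by deforming a representation together with a line. Wake and Wang-Erickson treated
pseudodeformations at prime level \cite{WWE20}, and at some squarefree levels where
$\bT$ is a complete intersection \cite{WWE21}. Levels that are the square of a prime
are studied in \cite{LW,LMP}. For $p\ge5$, Hsu, Pozzi, and Wang-Erickson \cite{HPWE}
conjecture a description of the kernel of $R\to\bT$ in all weights $k\ge2$. They show
that the Hasse invariant can obstruct injectivity when $p-1$ divides $k$. In weight
$2$, this divisibility singles out the primes $2$ and $3$.

Residually reducible modularity theorems for representations in characteristic zero are
proved in \cite{SW99,Pan,DT} for odd $p$, and in the preprint \cite{OAI} for $p=2$.
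They do not determine torsion or nilpotent elements in $R$, and we do not use them.

\subsection{Method}
The numerical criterion of Wiles and Lenstra \cite{Wiles,Lenstra}, used for reducible
representations in \cite{SW97}, cannot apply to a ring that is not Gorenstein. We apply
the duality behind it to a proper scheme over $R$ instead. This scheme parameterizes
representations that are generated by their ordinary line at $p$, and its derived
structure is Gorenstein. We prove that its dualizing complex has no higher cohomology,
and that the sections are spanned by lower-left matrix entries. The Weil pairing on a
modular Jacobian defines a linear form on these sections. Duality turns this form into
a function that is supported on the modular locus. If the function is a unit at a single
cusp form, then $R=\bT$. We check this by Wiles's level-raising computation, starting
from Mazur's results \cite{Mazur} when $p$ is odd and from the curve $X_1(15)$ when
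$p=2$.

Several other ingredients have precedents. Rigidifying by a line comes from \cite{CE},
and proper moduli spaces over pseudodeformation rings appear in \cite{WE}. Cohomology of
a Borel subgroup and good filtrations are used in \cite{DKSW} to handle equal residual
characters. Our vanishing argument is modeled on Teleman's \cite{Teleman}.

\subsection{Organization of the paper}
Section \ref{sec:def} defines $R$ and $\bT$, and Section \ref{sec:arith} collects the
arithmetic inputs. Section \ref{sec:complex} builds a complex that computes $R$ and
proves vanishing and duality for it. Section \ref{sec:A} proves Theorem \ref{thm:A} and
Theorem \ref{thm:B}(1). Section \ref{sec:B} removes the auxiliary prime.

\subsection{Notation and conventions}
We write $G_\ell\supset I_\ell$ for decomposition and inertia groups, $\Fr_\ell$ for an
arithmetic Frobenius element, and $\gamma_\ell$ for a lift of a generator of tame inertia.
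Complex conjugation is $\sigma_\infty$, and $\kappa$ is the $p$-adic cyclotomic character.
The pseudorepresentation of $\rho$, in the sense of \cite{Chenevier}, is $\psi(\rho)$, and
$\Db=\psi(\omega\oplus1)$. The lower-left entry of a matrix $x$ is $c(x)$, and
$x^*=\tr(x)-x$.

Let $\Sigma$ be the union of $Q$ and the set of places dividing $Np\infty$. Let $\Gamma$ be
the Galois group over $\Q$ of the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified
outside $\Sigma$. Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{q\in Q}\F_q^\times$.

Complexes are graded homologically. A complex is \emph{connective} if $H_i=0$ for $i<0$.

\section{Pseudodeformation rings and Hecke algebras}\label{sec:def}

In this section, we write the conditions of \cite{WWE21,HWWE} in a form that also makes
sense when $p=2$.

\subsection{Cocycles at $p$}
Let $\Theta=\Z_p[\![u-1]\!]$. Let $\lambda:G_p\to\Theta^\times$ be the unramified character
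with $\lambda(\Fr_p)=u$, and put $\theta=\kappa\lambda^{-2}$. For a profinite
$\Theta$-module $M$, Kummer theory and the valuation of $\Q_p^{\rm nr}$ give a map
\[
\val:Z^1(G_p,M(\theta))\to H^1(I_p,M(1))=(\Q_p^{\rm nr})^\times\hat\otimes M\to M.
\]

\begin{lem}\label{lem:cocycles}
There is an isomorphism $Z^1(G_p,M(\theta))\cong M\oplus M\oplus M[u^2-1]$, natural in
$M$, whose third coordinate is $\val$.
\end{lem}

\begin{proof}
The functor $Z^1$ is represented by a profinite module $\mathcal D$, and $\val$ by an
element $\delta\in\mathcal D$. Let $M$ be finite. Restriction maps $H^1(G_p,M(\theta))$
onto the Frobenius invariants of $H^1(I_p,M(\theta))$, so the image of $\val$ is
$M[u^2-1]$. Local duality and the Euler characteristic formula give
$\#Z^1=(\#M)^2\cdot\#M/(u^2-1)M$. Hence $\#\Hom(\mathcal D/\delta,M)=(\#M)^2$ for all
$M$, and $\mathcal D/\delta$ is free of rank $2$. So
$\mathcal D\cong\Theta^2\oplus\Theta\delta$, and the image of $\val$ shows that
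$\Theta\delta\cong\Theta/(u^2-1)$.
\end{proof}

We fix such an isomorphism. Let $(\tau_1,\tau_2,\tau_3)$ be the coordinates of the
coboundary $1-\theta$. Then $\tau_3=0$.

\subsection{Deformation conditions}
Put $\varphi=1$ if $p\nmid N$, and $\varphi=u+\varepsilon_p$ if $p\mid N$. We also allow
\emph{relaxed} levels, for which $N=1$ and $\varphi=u^2-1$.

\begin{defn}\label{defn:level}
Let $A$ be a complete Noetherian local $\Theta$-algebra. Let $\rho:G_{\Q,\Sigma}\to E^\times$
be a Cayley--Hamilton representation over $\Db$ with scalar ring $A$. It has the given
level if the following conditions hold.
\begin{enumerate}
\item We have $\det\rho=\kappa$ and $\tr\rho(\sigma_\infty)=0$.
\item For $\ell\mid N$ with $\ell\ne p$, the element $\nu_\ell=\rho(\gamma_\ell)-1$
satisfies $\tr\nu_\ell=0$ and $(\rho(\Fr_\ell)+\varepsilon_\ell\ell)\nu_\ell=0$.
\item We have $\psi(\rho)|_{G_p}=\psi(\kappa\lambda^{-1}\oplus\lambda)$, and
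\[
(\rho(\sigma)-\kappa\lambda^{-1}(\sigma))(\rho(\tau)-\lambda(\tau))=0
\qquad(\sigma,\tau\in G_p).
\]
\item We have $\varphi\cdot\val(z)=0$, where $z=\lambda^{-1}\rho|_{G_p}-\theta$.
\end{enumerate}
\end{defn}

The identity in (3) is that of Calegari--Specter \cite{CS}. It can be rewritten as
\begin{equation}\label{eq:z}
z(\sigma)z(\tau)=(1-\theta(\tau))z(\sigma),
\end{equation}
and it says that $z\in Z^1(G_p,E(\theta))$. So (4) makes sense.

We impose these conditions on the universal Cayley--Hamilton algebra, as in
\cite[\S3]{WWE21}: one divides the algebra by a two-sided ideal, and the scalar ring by the
traces and determinants of its elements. This gives the universal scalar ring $R=R_{N,Q}$,
which is topologically generated by $u$ and traces. Every $\rho$ factors through $\Gamma$,
because its reduction modulo the radical of $E$ factors through $\omega$.

\begin{rem}
For odd $p$ and $Q=\emptyset$, these are the conditions of \cite{WWE21,HWWE}. Indeed, (2) and
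its image under $*$ give all the unramified-or-Steinberg identities. Condition (3) says that
$\rho|_{G_p}$ is upper triangular, for a generalized matrix algebra (GMA) structure on $E$,
with unramified lower-right character. In particular, $u$ is determined by traces. By Kummer
theory, $\val(z)=0$ is the finite-flat condition. So (4) means finite-flat, unless
$\varepsilon_p=-1$, in which case it adds nothing to ordinarity.
\end{rem}

\subsection{Modular forms}
Consider the newforms $f$ over $\oQ_p$ of weight $2$ and trivial character such that
\begin{itemize}
\item the residual pseudorepresentation of $f$ is $\Db$,
\item the conductor of $f$ divides $N\prod_Qq^2$, or $p\prod_Qq^2$ if the level is relaxed, and
\item $w_\ell f=\varepsilon_\ell f$ for each $\ell\mid N$ that divides the conductor.
\end{itemize}
These forms are ordinary, since they are residually reducible at $p$. Let $u(f)$ be the
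Frobenius eigenvalue on the unramified quotient of $\rho_f|_{G_p}$. If $p$ divides the
conductor, then $u(f)=-w_p(f)$ and $\val(z)\ne0$. Otherwise $\val(z)=0$.

By local-global compatibility, each such $f$ gives a map $R\to\oQ_p$. So does each
Eisenstein representation $\kappa\chi^{-1}\oplus\chi$, where $\chi$ is a character of
$\Delta_Q$. We define $\bT=\bT_{N,Q}$ to be the image of $R$ under the product of all these
maps, and $\bT^0$ to be its image under the cuspidal ones. Thus $\bT$ is generated by $u$ and
the Hecke operators away from $\Sigma$. For odd $p$, in the situation of Theorem \ref{thm:B},
it is the Hecke algebra of \cite{WWE21,HWWE}.

\section{Arithmetic preliminaries}\label{sec:arith}

In this section, we present $\Gamma$ relative to its decomposition groups. We also choose the
cusp form at which our criterion will be checked.

\subsection{A presentation of $\Gamma$}
Let $r$ be the number of primes $\ell\mid N$ other than $p$, so that
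$\#(\Sigma\setminus Q)=r+2$. Choose $m$ topological generators of $\Gamma$. Form the free
profinite product of the $G_v$, for $v\in\Sigma\setminus Q$, and a free group of rank $m$. Let
$\cF$ be its largest quotient in which the kernel of $\omega$ is pro-$p$. Put $t=m+r+1$.

\begin{lem}\label{lem:pres}
If $Q\ne\emptyset$, then the kernel $\mathcal R$ of $\cF\to\Gamma$ is generated, as a closed
normal subgroup, by $t$ elements $r_1,\dots,r_t$.
\end{lem}

\begin{proof}
By Nakayama's lemma, it suffices to show $\dim\Hom_{\cF}(\mathcal R,M)\le t$ for each
$M=\F_p(i)$. Write $z^1,h^2$ for the dimensions of $Z^1$ and $H^2$ of $G_{\Q,\Sigma}$ with
coefficients in $M$, and $z^1_v,h^j_v$ for the local dimensions.

Inflation embeds $H^2(\Gamma,M)$ in $H^2(G_{\Q,\Sigma},M)$. By Poitou--Tate duality, the latter
surjects onto $\bigoplus_{\Sigma\setminus Q}H^2(G_v,M)$, because $Q\ne\emptyset$. A class that
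dies on $\cF$ dies on each of these $G_v$. The inflation-restriction sequence therefore gives
\[
\dim\Hom_\cF(\mathcal R,M)\le m+\sum_{v\in\Sigma\setminus Q}(z^1_v-h^2_v)-(z^1-h^2).
\]
The difference $z^1_v-h^2_v$ is $1$ for $v\nmid p\infty$, is $2$ for $v=p$, and is
$1-h^0_\infty$ for $v=\infty$. The global Euler characteristic formula gives
$z^1-h^2=2-h^0_\infty$. These values hold also for $p=2$, and the bound is $m+r+1$.
\end{proof}

\subsection{Cocycles that vanish at $p$}

\begin{lem}\label{lem:c}
Let $p$ be odd, let $\ell\ne p$ be prime, and let $M$ be a $\Z_p$-module of finite length. Let
$c\in Z^1(G_\Q,M(-1))$ vanish on $G_p$ and on all inertia groups away from $\ell$.
\begin{enumerate}
\item If $c(\gamma_\ell)=0$, then $c=0$.
\item If $p\mid\ell-1$ and $(\ell-1)M=0$, then $\frac{\ell-1}{12}\,c(\gamma_\ell)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we may assume $M=\F_p$. The $\omega^{-1}$-part of the class group of $\Q(\mu_p)$ vanishes
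by Herbrand's theorem, so $c$ is a coboundary. It is zero on $G_p$, hence zero. For (2), pair $c$
with the cocycle $(\kappa^2-1)/24$, which has values in $\Z_p(2)$. The local invariants vanish
away from $\ell$. At $\ell$ the invariant is a unit multiple of
$\frac{\ell^2-1}{24}c(\gamma_\ell)$. Their sum is zero.
\end{proof}

\subsection{A base form}\label{ss:base}
A \emph{pair} $(V,L)$ is a Galois representation on a free module $V$ of rank $2$, together with
a $G_p$-stable rank one summand $L$ such that $V/L$ is unramified at $p$. We let $u$ be the
Frobenius eigenvalue on $V/L$, so that Definition \ref{defn:level} applies. If the residual line
$\bar L$ is not $G_\Q$-stable, then $(\bar V,\bar L)$ has only scalar endomorphisms, and so it
has a universal deformation ring.

For odd $p$, choose a prime $N_0$ such that $(N_0-1)/12$ has $p$-adic valuation $1$. Let $\cO$ be
the $p$-Eisenstein completion of the cuspidal Hecke algebra of level $N_0$. Its Eisenstein ideal
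is principal of index $p$, and $J_0(N_0)$ has a rational point of order $p$ killed by this ideal
\cite[II.9.7, II.11.1, II.16.1]{Mazur}. In particular, $\cO$ is a discrete valuation ring with
residue field $\F_p$. For $p=2$, let $N_0=15$ and $\cO=\Z_2$.

In both cases, fix $\cO\subset\oQ_p$ and let $f$ be the corresponding newform. We use the
following notation.
\begin{itemize}
\item $F$ is the fraction field of $\cO$, $v$ is its normalized valuation, and $\fd$ is the
different of $\cO/\Z_p$.
\item $\cV_0$ is the summand of $T_pJ_0(N_0)$ given by $\cO$. It is free of rank $2$ over $\cO$.
\item $L\subset\cV_0$ is the saturated line on which $I_p$ acts by $\kappa$, and $V\subset\cV_0$
is the Galois submodule generated by $L$.
\item $\iota=\len_\cO\cV_0/V$, and $\mathcal S=\Sym^2V\otimes F/\cO$.
\end{itemize}

\begin{lem}\label{lem:base}
\begin{enumerate}
\item $\bar V$ is ramified at every prime dividing $N_0$, and $H^2(G_\infty,\ad^0V)=0$.
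\item The deformation ring $R_0$ of $(\bar V,\bar L)$ of level $N_0$, with the signs of $f$, is
$\cO$.
\item $\len H^0(G_\Q,\mathcal S)\ge\iota+\sum_{\ell\mid N_0}v(2)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The case $p>2$.} Use a basis $\be_1\in L$, $\be_2$ of eigenvectors for some
$\sigma_0\in I_p$ with $\omega(\sigma_0)\ne1$. Then $\bar V=\sm\omega0*1$ with $*\ne0$, and (1)
follows from Lemma \ref{lem:c}(1). Scale $\be_2$ so that $\nu_{N_0}=\sm a{-a^2}1{-a}$ in the
universal deformation.

We claim that $A=R_0/(a)$ is $\F_p$. Let $\mathfrak b\subset A$ be generated by the upper-right
entries. Modulo $\m_A\mathfrak b$, these entries form a Kummer cocycle with valuation zero at every
prime. It is therefore a coboundary, and it vanishes at $\sigma_0$. So $\mathfrak b=0$. The
lower-right character is now unramified everywhere, hence trivial. Condition (2) of Definition
\ref{defn:level} gives $N_0=1$ in $A$. Lemma \ref{lem:c}(2), applied to $\kappa^{-1}c$ over finite
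quotients of $A$, gives $p=0$ in $A$. Lemma \ref{lem:c}(1) then shows that the deformation over $A$
is constant. This proves the claim.

Thus $R_0$ has maximal ideal $(a)$ and surjects onto $\cO$, which proves (2). We have
$\cV_0=\cO\be_1\oplus\cO a^{-\iota}\be_2$. The rational point of order $p$ shows that
$a^{-\iota}\be_2$ is Galois-fixed modulo $a$. Applying $\nu_{N_0}$, we get $\iota\le1$. Since
$\bar V$ has a non-zero fixed vector, (3) follows.

\emph{The case $p=2$.} The curve $X_1(15)$ is $y^2+xy+y=x^3+x^2$, of discriminant $-15$. The point
$(0,0)$ has order $4$, and its double $(-1,0)$ is not in the kernel of reduction at $2$. So the
$2$-torsion is the permutation module for $F'=\Q(\sqrt{-15})$, and its connected line at $2$ is not
Galois-stable. Hence $T_2X_1(15)$ is generated by its connected line and is isomorphic to $V$. Since
$X_1(15)\to X_0(15)$ has degree $4$, we get $\iota\le2$.

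As $V$ is free over $\Z_2[\sigma_\infty]$, the module $\ad^0V$ is the sum of a free module and the sign
character. This gives (1). The square of a primitive vector fixed modulo $4$ is fixed modulo $8$. Also
$H^0(G_\Q,\Sym^2\bar V)$ has dimension at least $2$, since Galois acts through a group of order $2$. So
$\#H^0(G_\Q,\mathcal S)\ge16$, which is (3).

For (2), we show that every deformation to $\F_2[\epsilon]$ is trivial. In the basis $\be_1\in L$,
$\be_2=\sigma_\infty\be_1$, its restriction to $G_{F'}$ is $1+\epsilon\sm\chi{\eta'}\eta\chi$. Here $\chi$
and $\eta$ are quadratic characters, $\chi$ is fixed by conjugation, and $\eta'$ is the conjugate of
$\eta$. They are unramified above $\ell=3,5$, because $\rho(\gamma_\ell)^2=1$.

The prime $2$ splits in $F'$. The character $\eta$ is trivial at one prime above $2$, and it is the Kummer
class of a unit at the other. So it is the Kummer class of an element with even valuations. The class
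group of $F'$ has order $2$ and is generated by the prime above $3$, so this element is one of
$\pm1,\pm3$ up to squares. Only $1$ is a square in $\Q_2$, so $\eta=0$. Finally, $\chi$ is unramified
everywhere. Choosing $\Fr_3\in G_{F'}$, condition (2) gives $\chi(\Fr_3)=0$. So $\chi=0$.
\end{proof}

\section{A self-dual complex computing $R$}\label{sec:complex}

Throughout this section, $Q$ is non-empty. The results are Propositions \ref{prop:H0}, \ref{prop:van},
and \ref{prop:dual}.

\subsection{Invariants of a Borel subgroup}
Let $S^\pol$ be the polynomial ring over $\Theta$ on the entries of the following matrices:
\begin{itemize}
\item $x_i=\sm0{y_i}0{\tau_i}$ for $i=1,2,3$, where the $y_i$ are variables;
\item generic matrices $g_\infty,g_1,\dots,g_m$;
\item for each $\ell\mid N$ other than $p$, a generic matrix $\phi_\ell$ and a generic traceless matrix
$\nu_\ell$.
\end{itemize}
Apart from the $x_i$, there are $s=1+m+2r=r+t$ matrices. Let $\fc$ be the ideal generated by their
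lower-left entries $c_1,\dots,c_s$.

The upper triangular subgroup $B\subset\mathrm{PGL}_2$ acts by conjugation. Its diagonal torus gives a
grading by \emph{weight}, in which upper-right entries have weight $1$ and lower-left entries have weight
$-1$. Write $M^{(k)}$ for the weight $k$ part of $M$, and $M\langle k\rangle$ for the twist of $M$ by the
character of weight $k$. Cohomology of $B$ is that of the group scheme. Let $M_2$ be the module of
$2\times2$ matrices, and put
\[
\Lambda^\pol=(S^\pol)^B,\qquad E^\pol=(S^\pol\otimes M_2)^B.
\]

\begin{lem}\label{lem:inv}
\begin{enumerate}
\item The modules $S^\pol\otimes M_2^{\otimes a}\langle k\rangle$, for $a,k\ge0$, are $B$-acyclic.
\item $\Lambda^\pol$ is a finitely generated $\Theta$-algebra, generated by traces and determinants of
words in the matrices. $E^\pol$ is a finite $\Lambda^\pol$-module spanned by words. The map
$c:E^\pol\to S^\pol\langle1\rangle^B$ is onto.
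\item Suppose given elements $x_i,g_\infty,g_i,\phi_\ell,\nu_\ell$ of a Cayley--Hamilton algebra over a
$\Theta$-algebra $A$, such that
\[
\tr\nu_\ell=0,\quad\tr x_i=\tau_i,\quad\det x_i=0,\quad x_ix_j=\tau_jx_i.
\]
Then traces and determinants of words define a homomorphism $\Lambda^\pol\to A$.
\end{enumerate}
\end{lem}

\begin{proof}
We may work with $G=\SL_2$ and its Borel subgroup. In this proof, $V$ is the standard representation and
$L$ is its stable line. We use the following facts about the coordinate ring $\Z[M_2^b]$.
\begin{itemize}
\item It has a good filtration, and its invariants are generated by finitely many traces and determinants
of words \cite{Donkin}. Applying this with one more matrix shows that its $M_2$-valued covariants form a
finite module spanned by words.
\item Its ring of invariants represents two-dimensional pseudorepresentations of the free algebra
\cite[Thm.~1.15]{Chenevier}.
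\item $\Z[M_2^b]\otimes V^{\otimes a}\otimes(V/L)^{\otimes j}$ is $B$-acyclic for $j\ge-1$. This follows
from Kempf vanishing, because good filtrations are stable under tensor product and imply $G$-acyclicity
\cite[II.4, II.B]{Jantzen}.
\end{itemize}

Define $S^\flat$ in the same way as $S^\pol$, but with the traces of the $x_i$ and $\nu_\ell$ as free
variables. It is filtered by modules $\Theta\otimes\Z[M_2^s]\langle k\rangle$ with $k\ge0$. So
$S^\flat\otimes V^{\otimes a}\otimes(V/L)^{\otimes j}$ is acyclic for $j\ge-1$. Now $S^\pol$ is the quotient
of $S^\flat$ by a regular sequence of invariants. Passing to this quotient therefore preserves acyclicity
and commutes with taking invariants. This proves (1). It also proves the last claim of (2), since the
kernel of $c$ on $M_2$ is $\Z\oplus\Hom(V,L)$.

Let $\cA=\Theta\otimes\Z[M_2^{3+s}]$. Let $J$ be the ideal of $2\times2$ minors of the $6\times2$ matrix
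obtained by stacking three generic matrices $x_i$. These minors are the $\det x_i$ and the entries of
$x_ix_j^*$. Computing sections on $G/B=\mathbb P^1$ gives $\mathrm{Ind}_B^GS^\flat=\cA/J$.

In degree $i\ge1$, the Eagon--Northcott resolution of $\cA/J$ is
$\cA\otimes\bigwedge^{i+1}(V^{\oplus3})\otimes D^{i-1}V$, where $D^k$ denotes a divided power. The exterior
power is a sum of tensor powers of $V$. The exact sequences
\[
0\to D^kV\to D^{k-1}V\otimes V\to D^{k-2}V\to0
\]
show that this term has no $G$-cohomology above degree $(i-1)/2$, even after tensoring with $M_2$. By
dimension shifting, invariants and $M_2$-valued covariants of $\cA/J$ lift to $\cA$, and $J^G$ is generated by
the $\det x_i$ and the $\tr(x_ix_j^*e)$ for words $e$. This proves (2) and (3).
\end{proof}

\subsection{The complex}
Associate $g_\infty$, $g_i$, and $\phi_\ell$ with $\sigma_\infty$, the free generators of $\cF$, and
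$\Fr_\ell$. Then $\omega\oplus1$ defines an $\F_p$-point of $S^\pol$, with $y_i=0$ and $\nu_\ell=0$. Let
$\Lambda$ be the completion of $\Lambda^\pol$ at the image of this point. Let $S$ and $E$ be the base changes
of $S^\pol$ and $E^\pol$ to $\Lambda$. This flat base change commutes with $B$-cohomology.

Put $X_\ell=\phi_\ell+\varepsilon_\ell\ell$. Let $S'$ be the quotient of $S$ by the elements
\begin{equation}\label{eq:loc}
\varphi y_3,\quad\tr g_\infty,\quad\det g_\infty+1,\quad\det g_i-\kappa(g_i),\quad\det\phi_\ell-\ell,
\end{equation}
and by $\det\nu_\ell$ and the entries of $X_\ell\nu_\ell$. For each $\ell$, the last five equations give an
equivariant complex
\begin{equation}\label{eq:Pf}
S\xrightarrow{d_3}S\oplus M_2(S)\xrightarrow{d_2}S\oplus M_2(S)\xrightarrow{d_1}S.
\end{equation}
Omitting the index $\ell$, its differentials are
\[
d_1(a,e)=a\det\nu+\tr(eX\nu),\quad d_2(a,e)=(\tr(eX),\nu e-aX^*),\quad d_3(1)=(\det\nu,-\nu X^*).
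\]
For the pairing $aa'+\tr(e^*e')$, the map $d_2$ is alternating, $d_1$ is given by its Pfaffians, and $d_3$ is
the transpose of $d_1$. Over any field of characteristic not $\ell$, the five equations have codimension $3$
in the locus $\det\phi=\ell$; one checks this separately for $\nu=0$ and $\nu\ne0$. So \eqref{eq:Pf} is a
self-dual resolution there \cite{BE}.

The equations at different places involve disjoint variables and define flat $\Z_p$-algebras. Hence $S'$ is
resolved by the tensor product of the complexes \eqref{eq:Pf} and the Koszul complex on \eqref{eq:loc}. By
Lemma \ref{lem:inv}, $S'\langle k\rangle$ is acyclic for $k\ge0$, and its invariants lift to
$S\langle k\rangle$. Moreover, $S'^B$ is the quotient of $\Lambda$ by the invariant equations above and by
\[
\varphi\tr(x_3e),\qquad\tr(X_\ell\nu_\ell e)\qquad(e\in E).
\]

Let $E'$ be the image of $E$ in $M_2(S')$. It is a profinite Cayley--Hamilton algebra. We define a continuous
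homomorphism $\rho:\cF\to E'^\times$ with determinant $\kappa$ by the associations above and the rules
\[
\rho(\gamma_\ell)=1+\nu_\ell,\qquad\rho|_{G_p}=\lambda\cdot(\theta+z).
\]
Here $z$ is the cocycle with coordinates $(x_1,x_2,x_3)$. The tame relation at $\ell$ follows from
$X_\ell\nu_\ell=0$ and its image under $*$.

The matrices $\rho(r_j)$ give an equivariant map from the coordinate ring $\mathcal G$ of $\SL_2^t$ to $S'$.
Using evaluation at the identity $\mathcal G\to\Z_p$, put
\[
P=S'\otimes^{\mathrm L}_{\mathcal G}\Z_p,\qquad K(k)=\RG(B,P\langle k\rangle).
\]
We use two models for $P$.
\begin{itemize}
\item The \emph{bar model} has terms $S'\otimes\mathcal G^{\otimes i}$. It is $B$-equivariant.
\item The \emph{Koszul model} is the tensor product of our resolution of $S'$ and the Koszul complex on
homogeneous lifts of $\rho(r_j)_{12}$, $\rho(r_j)_{21}$, and $\rho(r_j)_{22}-1$. It is equivariant for the
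torus. It is a finite free complex over $S$, of length $n=4m+7r+6$.
\end{itemize}

\begin{prop}\label{prop:H0}
The complex $K(k)$ is connective for $k\ge0$, and $H_0K(0)=R$. The $R$-module $C=H_0K(1)$ is spanned by the
elements $c(\rho(g))$ for $g\in\cF$.
\end{prop}

\begin{proof}
Apply the preceding discussion with additional generic matrices of determinant $1$. It shows that the terms
of the bar model are acyclic, which gives connectivity. The claim about $C$ follows from Lemma
\ref{lem:inv}(2), since $\rho(\cF)$ spans $E'$.

The ring $H_0K(0)$ is the quotient of $S'^B$ by the differences
\[
\Phi(\rho(r_1),\dots,\rho(r_t))-\Phi(1,\dots,1),\qquad\Phi\in(S'\otimes\mathcal G)^B.
\]
Each $\Phi$ is a polynomial in traces and determinants of words. Over $H_0K(0)$, the pseudorepresentation of
$E'$ factors through the quotient by the $\rho(r_j)-1$. This gives a Cayley--Hamilton representation of
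$\Gamma$ of the given level, and hence a map $R\to H_0K(0)$.

Conversely, take the universal representation over $R$, and let $x_i$ be the coordinates of its cocycle $z$.
By naturality in Lemma \ref{lem:cocycles}, the $x_i$ lie in the span of the values of $z$, and they satisfy
$\tr x_i=\tau_i$. The determinant vanishes on this span, and \eqref{eq:z} gives $x_ix_j=\tau_jx_i$. So Lemma
\ref{lem:inv}(3) gives a map $\Lambda\to R$, and it kills all the relations listed above. Both maps preserve
$u$ and traces, so they are inverse to each other.
\end{proof}

\subsection{Removing the locus where the line is stable}
The group $B$ acts freely on the complement of $V(\fc)$ in $\Spec S$. Indeed, a matrix with invertible
lower-left entry is uniquely $B$-conjugate to one of the form $\sm0*1*$. Let $Y$ be the quotient scheme, which
is covered by these slices. Put
\[
K^\circ(k)=\RG(Y,P\langle k\rangle).
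\]

\begin{prop}\label{prop:van}
We have $K(k)\cong K^\circ(k)$ for $k\ge1$, and there is an exact triangle
\[
\Z_p[\Delta_Q]\to K(0)\to K^\circ(0).
\]
In particular, $K^\circ(0)$ and $K^\circ(1)$ are connective.
\end{prop}

\begin{proof}
The fiber of $K(k)\to K^\circ(k)$ is $\RG(B,Z\langle k\rangle)$, where $Z=\RG_\fc(P)$ is local cohomology. In
the Koszul model, $Z=H^s_\fc(S)\otimes_SP[-s]$. The module $H^s_\fc(S)$ has weights at least $s$. Its weight $s$
part is $\bar S\cdot(c_1\cdots c_s)^{-1}$, where $\bar S$ is the quotient of $S$ by all off-diagonal variables.
Diagonal entries are integral over $\Lambda$ in $\bar S$. So $\bar S$ is a finite product of complete regular
local rings of dimension $2m+3r+4$.

Exactly $r+t=s$ tensor factors of $P$ have generators of negative weight, and that weight is always $-1$. The
Koszul factor for $\rho(r_j)_{21}$ has one such generator, in degree $1$. The factor \eqref{eq:Pf} has two, given
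by $e=\sm0100$ in degrees $1$ and $2$. Over $\bar S$, the differential between these two is
$a_\ell=(\nu_\ell)_{11}$.

It follows that $Z$ has weights at least $0$, and that $Z^{(0)}$ is the Koszul complex over $\bar S$, starting in
degree $0$, on
\begin{equation}\label{eq:wt0}
\text{the weight $0$ elements of \eqref{eq:loc},}\qquad\rho(r_j)_{22}-1,\qquad a_\ell.
\end{equation}
The quotient of $\bar S$ by these $2m+3r+3$ elements classifies representations $\kappa\chi^{-1}\oplus\chi$, with
$\chi$ residually trivial and unramified at all primes outside $Q$. This quotient is $\Z_p[\Delta_Q]$, which has
dimension $1$. So the sequence is regular, and $Z^{(0)}\simeq\Z_p[\Delta_Q]$.

The coordinate on the unipotent radical of $B$ has weight $1$. Normalized cochains therefore give
$\RG(B,M)=M^{(0)}$ for every module $M$ with non-negative weights. Apply this to the homology of
$Z\langle k\rangle$.
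\end{proof}

\subsection{Duality}
Let $\mathbf D$ be Grothendieck duality over $\Lambda$. We normalize it to equal $\RHom_{\Z_p}(-,\Z_p)$ on
complexes whose homology is finitely generated over $\Z_p$.

\begin{prop}\label{prop:dual}
The scheme $Y$ is proper over $\Lambda$, and $P\langle1-k\rangle$ is the Grothendieck dual of $P\langle k\rangle$
on $Y$. Hence $\mathbf DK^\circ(k)\cong K^\circ(1-k)$.
\end{prop}

\begin{proof}
We use the valuative criterion. Take a point of $Y$ over a discretely valued field, with integral invariants.
Since $E$ is finite over $\Lambda$, the first basis vector generates an $E$-stable lattice. Up to scaling, this is
the only stable lattice whose reduction is generated by the marked line. So the point extends uniquely.

Before completion, $Y$ is smooth over $\Theta$ of relative dimension $n-1$. The top differential form on $S^\pol$
has weight $3$, coming from the $y_i$, and $\det(\mathrm{Lie}\,B)^\vee$ has weight $1$. So the dualizing complex of
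$Y$ is $\cO_Y\langle2\rangle[n]$.

The complexes \eqref{eq:Pf} are equivariantly self-dual up to shift. So is $\Z_p$ over $\mathcal G$, because the
normal space at the identity has trivial determinant. Among the elements \eqref{eq:loc}, only $\varphi y_3$ has
non-zero weight. Thus $\RHom_S(P,S)\cong P\langle-1\rangle[-n]$ equivariantly, and the proposition follows.
\end{proof}

\section{The isomorphism $R\cong\bT$ when $Q$ is non-empty}\label{sec:A}

Until \S\ref{ss:all}, the level is relaxed and $Q$ contains the prime factors of $N_0$. We use the notation of
\S\ref{ss:base}.

\subsection{A numerical criterion}
Each newform $f'$ of this level gives a $\oQ_p$-point of $Y$. The fiber of $\cO_Y\langle1\rangle$ there is
$\Hom(L_{f'},V_{f'}/L_{f'})$, where $(V_{f'},L_{f'})$ is the pair of $f'$ over $\oQ_p$. Call a linear form
$\mu:C\to\Z_p$ \emph{modular} if it is a sum of linear forms $\mu_{f'}$ on these fibers.

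The pair $(V,L)$ gives a point $x\in Y(\cO)$, with fiber $\cL=\Hom(L,V/L)$. Let $\ft$ be the $\cO$-module of
deformations of $(V,L)$ to $\cO\oplus(F/\cO)\epsilon$ of the given level.

\begin{prop}\label{prop:crit}
Suppose that $\ft$ has finite length, and that some modular $\mu$ satisfies $\len\ft+v(\mu_f(\cL))\le0$. Then
$R\cong\bT$.
\end{prop}

\begin{proof}
Since $K^\circ(1)$ is connective, $\mu$ defines a $\Lambda$-linear morphism
\[
K^\circ(1)\to C\to\Hom_{\Z_p}(\bT^0,\Z_p).
\]
Its dual is a morphism $\bT^0\to K^\circ(0)$. Let $\alpha$ be the image of $1$ in $R^\circ=H_0K^\circ(0)$. By
Proposition \ref{prop:van}, $R^\circ$ is a quotient of the local ring $R$. By construction, $\alpha$ is killed by
$\ker(R\to\bT^0)$. We will show that $\alpha(f)$ is a unit.

Extend scalars to $\cO$. The dual of $P\to x_*\cO$ is a morphism $x_*\cO\to P\langle1\rangle$. Let
$\xi\in C\otimes\cO$ be the image of $1$. Functoriality of duality gives $\alpha(f)=\mu(\xi)$. The ideal of $f$ kills
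$\xi$, so $\xi$ vanishes at all other newforms. Hence $\alpha(f)=\mu_f(\xi(x))$.

Write the completed local ring of $Y_\cO$ at the closed point of $x$ as $\cO[\![T_1,\dots,T_n]\!]$, with $x$ given by
$T=0$. There are no factors \eqref{eq:Pf} at a relaxed level. So $P$ is here the Koszul complex on $n$ elements
$\sum_jG_{ij}T_j$, and the quotient by them is the deformation ring of the pair. Thus $\len\ft=v(\det G(0))$. The map
from $P$ to the Koszul complex on the $T_j$ is multiplication by $\det G$ in top degree. Dualizing, we see that
$\xi(x)$ generates $\det G(0)\cdot\cL$. Therefore
\[
0\le v(\alpha(f))=\len\ft+v(\mu_f(\cL))\le0.
\]

So $\alpha$ is a unit, and $R^\circ$ is a quotient of $\bT^0$. By Proposition \ref{prop:van}, the $\Z_p$-module $R$
is generated by $\#\Delta_Q+\mathrm{rank}\,\bT^0=\mathrm{rank}\,\bT$ elements. Hence $R\cong\bT$.
\end{proof}

Let $a_q$ be the Hecke eigenvalues of $f$. Put $\delta_p=(p+1)^2-a_p^2$, and for $q\in Q$ put
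\[
\delta_q=\begin{cases}(q-1)((q+1)^2-a_q^2)&\text{if }q\nmid N_0,\\ q^2-1&\text{if }q\mid N_0.\end{cases}
\]
The product $\delta=\delta_p\prod_Q\delta_q$ is non-zero by the Weil bound.

\subsection{The tangent space}

\begin{lem}\label{lem:tangent}
We have $\len\ft\le v(\fd)-\iota+v(\delta)$.
\end{lem}

\begin{proof}
Choosing a basis adapted to the line, an element of $\ft$ gives an $F/\cO$-valued derivation of
$\Theta[y_1,y_2,y_3]/((u^2-1)y_3)$. Since $y_3(f)=0$, its value on $y_3$ is independent of the basis and is killed by
$u(f)^2-1$. This number is a unit multiple of $\delta_p$. So the submodule $\ft_1$ on which the value vanishes has
colength at most $v(\delta_p)$. On $\ft_1$, the derivation lifts to an $F$-valued one.

Consider the map
\[
\ft_1\to H^1(G_{\Q,\Sigma},\ad^0V\otimes F/\cO)\to H^2(G_{\Q,\Sigma},\ad^0V).
\]
Its image is locally trivial at $p$, by what we just saw, and at $\infty$, by Lemma \ref{lem:base}(1). The Tate dual
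of $\ad^0V$ is $\mathcal S$, also when $p=2$. By reciprocity, localization at $Q$ sends $\ft_1$ into the kernel of the
surjection
\begin{equation}\label{eq:PT}
\bigoplus_{q\in Q}H^0(G_q,\mathcal S)^\vee\to H^0(G_\Q,\mathcal S)^\vee.
\end{equation}

For $q\nmid N_0$, we have $\det(1-\Fr_q\mid\Sym^2V)=-\delta_q$, so the summand has length $v(\delta_q)$. For
$q\mid N_0$, the element $\gamma_q$ acts as $\sm1101$ in some basis. The inertia invariants of $\mathcal S$ are then an
extension of $\cO/2$ by $(F/\cO)(2)$, so the summand has length at most $v(2\delta_q)$. By Lemma \ref{lem:base}(3), the
kernel of \eqref{eq:PT} has length at most $\sum_Qv(\delta_q)-\iota$.

Let $\ft_0\subset\ft_1$ be the kernel of localization. At each $q\in Q$, its classes lift to
$H^1(G_q,\ad^0V\otimes F)$. This space consists of unramified classes if $q\nmid N_0$, and it is zero if $q\mid N_0$. So
the deformations in $\ft_0$ have level $N_0$. Lemma \ref{lem:base}(2) gives $\len\ft_0\le v(\fd)$.
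\end{proof}

\subsection{The Weil pairing}
For $M$ not divisible by $p^2$, let $\cV_M$ be the summand of $T_pJ_0(M)$ belonging to $\Db$. The corresponding summand
of the formal group of the N\'eron model over $\Z_p$ is of multiplicative type, because all the forms that occur are
ordinary. Let $\cV_M^+\subset\cV_M$ be its Tate module and $\mathrm{Lie}_M$ its Lie algebra. Put $W=W(\overline\F_p)$ and
fix a basis of $\Z_p(1)$. The cocharacter lattice gives an isomorphism
\begin{equation}\label{eq:Lie}
\cV_M^+\otimes W\cong\mathrm{Lie}_M\otimes W,
\end{equation}
which is compatible with homomorphisms of Jacobians.

\begin{lem}\label{lem:mu}
There is a modular $\mu$ with $v(\mu_f(\cL))\le\iota-v(\fd)-v(\delta)$.
\end{lem}

\begin{proof}
Let $M=p\prod_Qq^2$. For $\bh,\bh'\in\cV_M^+$, use the Weil pairing and the $f'$-components of $\bh,\bh'$ to define
\[
\mu_{f'}(\phi)=\langle\phi\bh_{f'},\bh'_{f'}\rangle,\qquad\phi\in\Hom(L_{f'},V_{f'}/L_{f'}).
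\]
This is well defined because $\cV_M^+$ is isotropic. The ring $\bT^0$ acts on $\cV^+_M$, with $u$ acting through $G_p$.
For $a\in R$, the sum $\mu$ of the $\mu_{f'}$ satisfies
\[
\mu(a\cdot c(\rho(g)))=\langle g\,a\bh,\bh'\rangle\in\Z_p.
\]
So $\mu$ is modular, by Proposition \ref{prop:H0}. The construction is bilinear in $\bh$ and $\bh'$. It therefore suffices
to obtain the bound with $\bh=\bh'\in\cV_M^+\otimes W$.

Let $\bh$ correspond under \eqref{eq:Lie} to the tangent vector at the cusp $\infty$ given by the standard parameter.
Define $\bh_0$ in the same way at level $N_0$. By the $q$-expansion principle, the component of $\bh_0$ in $L\otimes W$ is
a generator. The Weil pairing on $\cV_0$ is the trace of a perfect alternating pairing with values in $\fd^{-1}$. So, for a
generator $\phi$ of $\cL$,
\[
v\langle\phi\bh_{0,f},\bh_{0,f}\rangle=\iota-v(\fd).
\]

For $d\mid M/N_0$, let $\pi_d:X_0(M)\to X_0(N_0)$ be the degeneracy map. It raises the parameter at $\infty$ to the $d$th
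power. Hence $\pi_{1*}\bh=\bh_0$, and $\pi_{d*}\bh=0$ for $d>1$. The images of the $\pi_d^*$ span the $f$-part at level $M$.
If $G$ is the matrix of the operators $\pi_{d*}\pi_{d'}^*$ on $f$, it follows that
\[
\bh_f=\sum_d(G^{-1})_{d1}\pi_d^*\bh_{0,f},\qquad
\mu_f(\phi)=(G^{-1})_{11}\langle\phi\bh_{0,f},\bh_{0,f}\rangle.
\]
As in \cite[Ch.~2]{Wiles}, $G$ is a tensor product of local matrices. At $p$, at $q\mid N_0$, and at the other $q\in Q$, they
are respectively
\[
\begin{pmatrix}p+1&a_p\\a_p&p+1\end{pmatrix},\quad
\begin{pmatrix}q&a_q\\a_q&q\end{pmatrix},\quad
\begin{pmatrix}q^2+q&qa_q&a_q^2-q-1\\qa_q&q^2+q&qa_q\\a_q^2-q-1&qa_q&q^2+q\end{pmatrix}.
\]
The upper-left entries of their inverses are $(p+1)/\delta_p$, $q/\delta_q$, and $q/\delta_q$. For the last one, apply the
matrix to $(q,-a_q,1)$. Thus $v((G^{-1})_{11})=-v(\delta)$.
\end{proof}

Proposition \ref{prop:crit} and Lemmas \ref{lem:tangent} and \ref{lem:mu} prove that $R\cong\bT$ at every relaxed level
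containing the prime factors of $N_0$.

\subsection{Arbitrary levels}\label{ss:all}

\begin{proof}[Proof of Theorem \ref{thm:A} and Theorem \ref{thm:B}(1)]
Take any level, with $Q$ possibly empty. Then $R$ is a quotient of the ring of a large relaxed level, which we have shown to be
finite over $\Z_p$ and reduced. So $R$ is finite over $\Z_p$, the ring $R[1/p]$ is reduced, and each $\oQ_p$-point of $R$ is
Eisenstein or comes from a newform.

At an Eisenstein point, condition (2) of Definition \ref{defn:level} forces $\chi$ to factor through $\Delta_Q$. At a newform, the
Cayley--Hamilton algebra specializes to $M_2(\oQ_p)$, so the representation itself satisfies Definition \ref{defn:level}. By
local-global compatibility, the form has the required conductor and signs. Hence $R[1/p]=\bT[1/p]$. So the kernel of $R\to\bT$ is
the torsion subgroup of $R$, which is finite.

Now let $Q\ne\emptyset$. By Proposition \ref{prop:dual}, $K^\circ(0)=\RHom_{\Z_p}(K^\circ(1),\Z_p)$. Since $K^\circ(1)$ is
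connective, $H_1K^\circ(0)=0$ and $H_0K^\circ(0)=\Hom(C,\Z_p)$. Proposition \ref{prop:van} gives an exact sequence
\[
0\to\Z_p[\Delta_Q]\to R\to\Hom(C,\Z_p)\to0.
\]
So $R$ is torsion-free, which proves Theorem \ref{thm:A}.

Finally, $R_N$ is obtained from $R_{N,\{q,q'\}}$ by killing inertia at both $q$ and $q'$. The ideal of scalars that this defines is
the sum of the ideals for $q$ and for $q'$, because $\det(x+y)=\det x+\det y+\tr(xy^*)$. Theorem \ref{thm:A} now gives the tensor
product formula.
\end{proof}

\begin{rem}
For $p=2$, this reproves the modularity of every elliptic curve over $\Q$ that has a rational point of order $2$ and good ordinary
or multiplicative reduction at $2$. The argument uses neither patching nor the Langlands--Tunnell theorem.
\end{rem}

\section{The kernel at squarefree level}\label{sec:B}

In this section, we prove the rest of Theorem \ref{thm:B}. Until \S\ref{ss:end}, $p$ is odd. Choose a prime $q\ge5$ not dividing
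$Np$, with $q\not\equiv\pm1\pmod p$ if $p\ge5$, and with $q\equiv2\pmod9$ if $p=3$. Give it the sign $\varepsilon_q=-1$. We descend
in two steps,
\[
R_q:=R_{N,\{q\}}\twoheadrightarrow R_{Nq}\twoheadrightarrow R_N.
\]
Let $\fz'=\ker(R_{Nq}\to\bT_{Nq})$.

\subsection{From level $Nq$ to level $N$}
This step is a form of Mazur's principle. Let $\cV$ be the summand of $\cV_{Nq}$ with the chosen signs, and let
$\cV^+=\cV\cap\cV_{Nq}^+$.

\begin{lem}\label{lem:cyclic}
The module $\cV^+$ is free of rank one over $\bT^0_{Nq}$, and it generates $\cV$ as a Galois module.
\end{lem}

\begin{proof}
The first claim is Ohta's form of the $q$-expansion principle \cite{Ohta}; we recall the argument. The module is faithful. By
\eqref{eq:Lie}, it suffices to show the vanishing of any regular differential $g$ on $X_0(Nq)_{\F_p}$ that has the chosen signs, is
killed by the maximal ideal, and has $a_1(g)=0$.

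Such a $g$ is determined by its Fourier expansion; if $p\mid N$, this uses that $g$ is an eigenvector for $w_p$. The Cartier
operator acts as $u$, so $a_{jp}(g)=a_j(g)$. Hence $a_j(g)=0$ for all $j$ prime to $M$, where $M$ is the prime-to-$p$ part of $Nq$.

Let $\ell\mid M$, and delete the terms of $g$ whose index is not prime to $M/\ell$. The result is a $w_\ell$-eigenvector of higher
level, with expansion supported on multiples of $\ell$. It is therefore $\pi_\ell^*g'$ for a rational differential $g'$ of level
prime to $\ell$, as in \cite[II.5.9]{Mazur}. The relation $\pi_1^*g'=\pm\pi_\ell^*g'$ forces $g'=0$, by comparing leading terms. So we
may replace $M$ by $M/\ell$. Repeating this gives $g=0$.

If $\cV^+$ did not generate $\cV$, then $\cV$ would have a quotient $\F_p$ with trivial action. Dually, there would be a subgroup
$\mu_p\subset J_0(Nq)$ on which $w_q=-1$. For odd $p$ of semistable reduction, every subgroup $\mu_p$ lies in the Shimura subgroup
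\cite[Thm.~1.1]{Vatsal}. But the odd part of the Shimura subgroup on which $w_q=-1$ is killed by $q-1$ \cite{LO}.
\end{proof}

\begin{prop}\label{prop:Mazur}
The cokernel of $\fz'\to\fz$ has order $3$ if $p=3$ and (b) holds. Otherwise it is zero.
\end{prop}

\begin{proof}
Let $\fj\subset\bT_{Nq}$ be the image of $\ker(R_{Nq}\to R_N)$. It is generated by the traces $\tr(\nu_q\rho(g))$. Put
\[
\fk=\ker(\bT_{Nq}\to\bT_N),\qquad\fk^0=\ker(\bT^0_{Nq}\to\bT^0_N).
\]
The cokernel in question is $\fk/\fj$, and $\fk$ injects into $\fk^0$.

Let $e$ be the idempotent for the eigenvalue of $\Fr_q$ that lifts $q$. It is conjugate to the idempotent that cuts out $\cV^+$. By
Lemma \ref{lem:cyclic}, $e\cV$ is free on a vector $\bh$ that generates $\cV$. Since $\nu_q=e\nu_q$, we have
$\nu_qg\bh=\tr(\nu_q\rho(g))\bh$. So $\nu_q\cV=\fj\bh$, and its saturation is $\fk^0\bh$. Thus $\fk^0/\fj$ is the torsion subgroup of
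$\cV/\nu_q\cV$. This is the corresponding summand of the component group of $J_0(Nq)$ at $q$.

We recall the description of that group \cite[\S\S2--3]{Ribet}. It is the discriminant group of the lattice of degree zero divisors
on the supersingular points of $X_0(N)_{\overline\F_q}$, for the diagonal pairing with weights $\#\mathrm{Aut}(x)/2$. It is
Eisenstein, and $-w_q$ acts as Frobenius. Since some $\varepsilon_\ell$ is $-1$, the degree condition is automatic on our summand. The
weights are at most $3$, so the summand vanishes when $p\ge5$.

Let $p=3$. The points of weight $3$ have $j$-invariant $0$. They correspond to the ideals $\mathfrak n\subset\Z[\zeta_3]$ with quotient
$\Z/N$. The involution $w_\ell$ conjugates the $\ell$-part of $\mathfrak n$, and Frobenius conjugates all of $\mathfrak n$. Our summand is
the eigenspace, in the $\F_3$-span of these ideals, where $w_\ell=\varepsilon_\ell$ and Frobenius is trivial. It has order $3$ in case
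(b), and it is zero otherwise.

It remains to show $\fk=\fk^0$ in case (b). Here the primes of sign $+1$ allow no ramification in Definition \ref{defn:level} beyond that
of finite-flat representations. We may discard them, so that $3\nmid N$. By \cite[Thm.~3.1.3]{Ohta}, the Eisenstein ideal of $\bT^0_N$
then has index equal to the $3$-part of $\frac1{24}\prod_{\ell\mid N}(\ell-1)$. The same formula at level $Nq$ gives the same index. So
$\fk^0$ lies in the Eisenstein ideal, which means that $\fk=\fk^0$.
\end{proof}

\subsection{From $R_q$ to level $Nq$}
We use the objects of \S\ref{sec:complex} for $Q=\{q\}$, noting that $\Delta_Q=1$. Since $p$ is odd, one of $\tau_1,\tau_2$ is a unit, say
$\tau_1$. The locus $y_1=0$ is then a slice for the unipotent radical of $B$. We replace $S$ by $S/(y_1)$, so that $B$-cohomology becomes
the weight zero part, and $E$ is the GMA with off-diagonal entries $S^{(\pm1)}$. Let $P$ be the Koszul model. Put $A=H_0(P)=S/\fa$, so that
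$A^{(0)}=R_q$. Let $\fM\subset S$ be the homogeneous maximal ideal.

Lift $\rho(\Fr_q)$ and $\rho(\gamma_q)$ to $\phi,\gamma\in E$. After conjugating both by an element congruent to $1$ modulo $\fM$, we have
$\phi=\mathrm{diag}(\alpha_1,\alpha_2)$. Put $c_q=c(\gamma)$. Use the characteristic polynomial to write $\gamma^q=\eta\gamma+\eta'$ with
$\eta,\eta'\in\Lambda$. Then
\begin{equation}\label{eq:h}
c(\phi\gamma\phi^{-1}-\gamma^q)=hc_q,\qquad h=\alpha_2/\alpha_1-\eta.
\end{equation}
So $hc_q=0$ in $A$. The value of $h$ at the Eisenstein point is $q^{-1}-q$.

\begin{lem}\label{lem:step1}
We have $R_{Nq}=R_q/c_qA^{(1)}$, and $\fz'\subset R_q[h]/c_qA^{(1)}$. In particular, $\fz'=0$ if $p\ge5$.
\end{lem}

\begin{proof}
The Steinberg condition at $q$ kills $(\alpha_2-q)c_qA^{(1)}$, and $\alpha_2-q$ is a unit. Conversely, modulo $c_q$ the restriction to $G_q$ is
upper triangular. Its diagonal characters are unramified, since $q\not\equiv1\pmod p$. The tame relation becomes $(\alpha_2^2-1)\nu_q=0$, which
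is the Steinberg condition. This proves the first claim.

The second follows because $h$ kills $c_qA^{(1)}$ and $R_q$ is torsion-free. If $p\ge5$, then $h$ is a unit.
\end{proof}

\subsection{The case $p=3$}
Now $h$ has valuation $1$ at the Eisenstein point. Call a prime $\ell\mid N$ \emph{active} if $\ell\equiv-\varepsilon_\ell\pmod3$. Equivalently,
$\ell\ne3$ and $(X_\ell)_{22}$ is not a unit.

\begin{prop}\label{prop:three}
Suppose that there is an active prime. Then $\#\fz'\le3$, and $\fz'=0$ unless (a) holds.
\end{prop}

The complex $P$ is a graded-commutative differential graded algebra, since the factors \eqref{eq:Pf} are \cite{BE}. Let $e_1,\dots,e_s$ be its
generators of degree $1$ and weight $-1$. We write $e_\ell$ for the one with $de_\ell=c(X_\ell\nu_\ell)$.

\begin{lem}\label{lem:sigma}
There is $\sigma\in P_1$ of weight $-1$ with $d\sigma=hc_q$, in which the coefficient of $e_\ell$ is a unit for every active $\ell$.
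\end{lem}

\begin{proof}
Let $J=(\fa/\fM\fa)^{(-1)}$, and let $A'$ be the quotient of $S$ that is an extension of $A$ by $J$. The obstruction to lifting $\rho$ to the GMA
over $A'$ lies in
\[
H^2(G_{\Q,\Sigma},J(-1))=H^2(G_{\Q,\Sigma},\mu_3)\otimes J.
\]
It vanishes at $3$, because $\varphi y_3=0$ in $A'$. At a prime $\ell\ne3$, its invariant is $\pm c(\phi\gamma\phi^{-1}-\gamma^\ell)$, for any lifts
$\phi,\gamma$ of the images of $\Fr_\ell,\gamma_\ell$. At $q$ this is $\pm hc_q$, by \eqref{eq:h}.

Let $\ell\mid N$ with $\ell\ne3$, and omit the index. Over $A'$, we have $\nu^2=0$, and $X\nu$ has only a lower-left entry. Applying $*$ to
$\phi\nu=X\nu-\varepsilon\ell\nu$ gives $\nu\phi^{-1}=\ell^{-1}X\nu-\varepsilon\nu$. Hence
\[
\phi\nu\phi^{-1}-\ell\nu=(\ell^{-1}-\varepsilon)X\nu.
\]
The factor $\ell^{-1}-\varepsilon$ is a unit exactly when $\ell$ is active. The invariants sum to zero, so
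$hc_q\equiv\sum_{\ell\text{ active}}\pm de_\ell$ modulo $\fM\fa=d(\fM P_1)$.
\end{proof}

Let $P'=P\oplus Pe_0$ be the Koszul extension with $de_0=c_q$. It contains the cycle $\xi=he_0-\sigma$. We use a periodic version of Tate's
construction \cite{Tate}:
\[
\hat P=P'[\beta,\beta^{-1}],\qquad\partial=d+\xi\beta^{-1},
\]
where $\beta$ has degree $2$ and weight $-1$. We divide $\hat P^{(0)}$ into columns. Column $2k$ is $P^{(k)}\beta^k$, and column $2k-1$ is
$P^{(k)}e_0\beta^{k-1}$. Besides the differential of $P$, the map $\partial$ has components $h$ and $c_q$, which lower the column by one, and a
component $\sigma$, which lowers it by two.

\begin{lem}\label{lem:onto}
Projection to column $0$ maps $H_0(\hat P^{(0)})$ onto $R_q[h]/c_qA^{(1)}$.
\end{lem}

\begin{proof}
For each generator of $P$, the sum of its degree and its weight is non-negative. The same is then true of the elements of
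$Z=H^s_\fc(S)\otimes P[-s]$. So $Z^{(j)}$ lies in degrees at least $-j$, and hence so does $K^\circ(-j)$ for $j\ge0$. For $k\ge1$, the complex
$P^{(-k)}=K(k)$ is $\Z_3$-dual to $K^\circ(1-k)$, by Propositions \ref{prop:van} and \ref{prop:dual}. Therefore
\[
H_i(P^{(-k)})=0\qquad(i\ge k\ge1).
\]
It follows that the subcomplex of columns at most $-2$ has $H_{-1}=0$. An element of $R_q[h]$ lifts to a chain in columns $0$ and $-1$ whose
boundary lies in this subcomplex. So the chain can be corrected to a cycle.
\end{proof}

\begin{lem}\label{lem:supp}
The homology of $\hat P$ is supported on $V(\fc)$.
\end{lem}

\begin{proof}
The complex $\hat P$ is periodic with finite free terms, and it is exact away from $\Spec A/(c_q)$. Since $Y$ is proper, it suffices to prove
exactness of its fiber at each finite field point of $\Spec A/(c_q)$ that lies over the closed point of $\Lambda$ and outside $V(\fc)$.

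Such a point is a representation $\sm\omega0*1$ with $*\ne0$, and it is unramified at $q$. By Lemma \ref{lem:c}(1), $\nu_\ell\ne0$ for some
$\ell\mid N$. The equation $X_\ell\nu_\ell=0$ shows that $\ell$ is active.

Where $c(\nu_\ell)\ne0$, the ideal resolved by \eqref{eq:Pf} is generated by three elements. So the homology of the fiber of \eqref{eq:Pf} is an
exterior algebra. The formula for $d_2$ shows that $e_\ell$ has coefficient zero in every boundary in this fiber. By Lemma \ref{lem:sigma}, the class
of $\xi$ has a non-zero component in the exterior algebra. Multiplication by $\xi$ is therefore exact on the homology of the fiber of $P'$. Hence the
fiber of $\hat P$ is exact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
By Lemmas \ref{lem:step1} and \ref{lem:onto}, it suffices to bound $H_0(\hat P^{(0)})$. By Lemma \ref{lem:supp}, we may replace $P$ by $Z$ in the
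construction of $\hat P$. The columns below $-1$ then vanish. Since $Z^{(0)}\simeq\Z_3$, columns $0$ and $-1$ form a subcomplex with homology
$\Z_3/h=\F_3$, in degree $-1$. The quotient complex is connective, with $H_0$ equal to
\[
U=Z^{(1)}_{-1}\big/\big(dZ^{(1)}_0+hZ^{(1)}_{-1}+\sigma Z^{(2)}_{-2}\big).
\]
Thus $H_0(\hat P^{(0)})$ is the kernel of the map $U\to\F_3$ given by multiplication by $\sigma$.

The module $Z^{(k)}_{-k}$ is free over $\bar S$. A basis is given by the products of $s-k$ of the $e_j$, divided by $c_1\cdots c_s$. On it, $\sigma$
acts as $\sum\sigma_je_j$, where $\sigma_j$ is the coefficient of $e_j$; the other coefficients of $\sigma$ lie in $\fc$. Let $\hat e_j\in U$ be the
basis element that omits $e_j$. In $U$ we have $\sigma_i\hat e_j=\pm\sigma_j\hat e_i$. So, for every active $\ell$, the element $\hat e_\ell$ generates
$U$ and has non-zero image in $\F_3$.

Taking boundaries shows that $\hat e_\ell$ is killed by every element of \eqref{eq:wt0} other than $a_\ell$. The degree one generators of the factor
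\eqref{eq:Pf} at $\ell$ show that it is also killed by $a_\ell^2$ and by $(X_\ell)_{11}a_\ell$. The quotient of $\bar S$ by \eqref{eq:wt0} and $h$ is
$\F_3$. Hence $\#U\le9$, and $\#U=3$ if $a_\ell$ kills $U$.

If there is a second active prime $\ell'$, then $a_\ell$ kills the generator $\hat e_{\ell'}$. If $\ell\equiv-1\pmod3$, then $(X_\ell)_{11}\equiv2\ell$
is a unit, and again $a_\ell$ kills $U$. The only remaining case is (a).
\end{proof}

\subsection{End of the proof}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)--(4)]
Part (2) follows from Lemma \ref{lem:step1} and Proposition \ref{prop:Mazur}.

Let $p=3$, and suppose first that no prime is active. Consider the universal GMA of level $N$, chosen to be upper triangular on $G_3$. Modulo the
maximal ideal, its lower-left entry gives a cocycle that is unramified at each $\ell\ne3$, because $(X_\ell)_{22}$ is a unit. By Lemma \ref{lem:c}(1) and
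Nakayama's lemma, the lower-left module is zero. The lower-right character is then unramified everywhere. So $R_N=\Z_3$ and $\fz=0$.

Suppose now that some prime is active. In case (b) there are at least two active primes, so (a) and (b) exclude each other. Propositions
\ref{prop:Mazur} and \ref{prop:three} then give all of (3), except for the non-vanishing of $\fz$ in case (a).

We prove this non-vanishing together with (4). Let $\ell$ be the active prime in case (a), and let $\ell=N$ in (4). Choose a discrete logarithm modulo
$\ell$. Over $\Z_p[a]/(a^2,(\ell-1)a)$, put $\chi=1+a\log$. Then $\kappa\chi^{-1}\oplus\chi$ has level $N$, and its trace is
$\kappa+1+(1-\kappa)a\log$. Let $I_R\subset R_N$ be the ideal of the Eisenstein point. Its image lies in the square-zero ideal $(a)$ and contains $2a$. So
$I_R/I_R^2$ is not killed by $(\ell-1)/12$.

The Eisenstein ideal $I\subset\bT_N$ maps isomorphically to its image $I^0\subset\bT^0_N$, so $I/I^2$ is a module over $\bT_N^0/I^0$. It therefore
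suffices to show that $(\ell-1)/12$ is zero in $\bT_N^0/I^0$. For $p=2$, this is \cite[II.9.7]{Mazur}.

In case (a), consider the GMA over $\bT^0_N$ given by the cusp forms. Its lower-left module is faithful. By Lemma \ref{lem:c}(1), it is generated by
$c(\nu_\ell)$, so it is free. Reducing modulo $I^0$ gives a cocycle with values in $(\bT^0_N/I^0)(-1)$ that takes the value $1$ at $\gamma_\ell$. Condition
(2) of Definition \ref{defn:level} shows that it is unramified at the other primes, and that $\ell=1$ in $\bT^0_N/I^0$. Lemma \ref{lem:c}(2) completes the
proof.
\end{proof}

\begin{thebibliography}{WWE21}
\bibitem[BE]{BE} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).
\bibitem[CE]{CE} F.~Calegari and M.~Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. 160 (2005).
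\bibitem[CS]{CS} F.~Calegari and J.~Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory 13 (2019).
\bibitem[Che]{Chenevier} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[DKSW]{DKSW} S.~Dasgupta, M.~Kakde, J.~Silliman, and J.~Wang, \emph{The residually indistinguishable case of Ribet's method for $\mathrm{GL}_2$}, preprint (2023).
\bibitem[Don]{Donkin} S.~Donkin, \emph{Invariants of several matrices}, Invent. Math. 110 (1992).
\bibitem[DT]{DT} A.~Dotto and J.~Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[HPWE]{HPWE} C.~Hsu, A.~Pozzi, and C.~Wang-Erickson, \emph{Universal modularity conjectures for elliptic modular forms: obstructions}, arXiv:2612.04287.
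\bibitem[HWWE]{HWWE} C.~Hsu, P.~Wake, and C.~Wang-Erickson, \emph{Explicit non-Gorenstein $R=\mathbb T$ via rank bounds I: Deformation theory}, arXiv:2209.00536.
\bibitem[Jan]{Jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., AMS (2003).
\bibitem[LMP]{LMP} J.~Lang, K.~M\"uller, and B.~Palvannan, \emph{Modularity theorems for Eisenstein congruences in prime-power level}, arXiv:2608.20125.
\bibitem[LW]{LW} J.~Lang and P.~Wake, \emph{The Eisenstein ideal at prime-square level has constant rank}, arXiv:2501.04162.
\bibitem[Len]{Lenstra} H.~W.~Lenstra, \emph{Complete intersections and Gorenstein rings}, in Elliptic curves, modular forms, and Fermat's last theorem, Int. Press (1995).
\bibitem[LO]{LO} S.~Ling and J.~Oesterl\'e, \emph{The Shimura subgroup of $J_0(N)$}, Ast\'erisque 196--197 (1991).
\bibitem[Maz]{Mazur} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
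\bibitem[Oht]{Ohta} M.~Ohta, \emph{Eisenstein ideals and the rational torsion subgroups of modular Jacobian varieties II}, Tokyo J. Math. 37 (2014).
\bibitem[OAI]{OAI} OpenAI, \emph{Fontaine--Mazur modularity at the prime 2}, preprint (2026), github.com/openai/math.
\bibitem[Pan]{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Rib]{Ribet} K.~Ribet, \emph{On modular representations of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ arising from modular forms}, Invent. Math. 100 (1990).
\bibitem[SW97]{SW97} C.~Skinner and A.~Wiles, \emph{Ordinary representations and modular forms}, Proc. Nat. Acad. Sci. USA 94 (1997).
\bibitem[SW99]{SW99} C.~Skinner and A.~Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Tat]{Tate} J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957).
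\bibitem[Tel]{Teleman} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\bibitem[Vat]{Vatsal} V.~Vatsal, \emph{Multiplicative subgroups of $J_0(N)$ and applications to elliptic curves}, J. Inst. Math. Jussieu 4 (2005).
\bibitem[WWE20]{WWE20} P.~Wake and C.~Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. 169 (2020).
\bibitem[WWE21]{WWE21} P.~Wake and C.~Wang-Erickson, \emph{The Eisenstein ideal with squarefree level}, Adv. Math. 380 (2021).
\bibitem[WE]{WE} C.~Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\bibitem[Wil]{Wiles} A.~Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).
\end{thebibliography}

\end{document}
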